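\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\makeatletter \@addtoreset{equation}{section} \makeatother

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{exam}[thm]{Example}

\def\pf{\noindent {\it Proof.\ }}
\def\qed{\hfill \rule{4pt}{7pt}\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\SL}{{\rm SL}_2(\mathbb{Z})}

\begin{document}

\begin{center}
{\large \bf Heegner Points and Forms of Half-Integral Weight\\[3pt] Modulo Powers of Primes}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
{\bf Abstract.}
Let $F$ be a newform of weight $2$ on $\Gamma_0(N)$, and let $m$ be any prime not dividing $N$. For a discriminant $\Delta$ which satisfies the Heegner condition and gives a twist of $F$ with odd functional equation, let $y_\Delta$ be the associated Heegner point. We show that the $m$-adic logarithms of the points $y_\Delta$, multiplied by $\sqrt{|\Delta|}$, are Fourier coefficients of a single $m$-adic cusp form of weight $5/2$. This form has the Hecke eigenvalues of $q\frac{d}{dq}F$, and its coefficient of index $|\Delta|$ vanishes if and only if $L'(F,\chi_\Delta,1)=0$. This establishes, in weight two, the $m$-adic version of Waldspurger's theorem for central derivatives proposed by Jochnowitz. As a consequence, we obtain congruences modulo $m^k$ between Heegner points on different quadratic twists.

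\section{Introduction}

This paper applies a level reduction argument from the theory of partition congruences to construct $m$-adic modular forms whose coefficients detect the vanishing of central derivatives of $L$-functions.

Let $F(z)=\sum a(n)q^n$, where $q=e^{2\pi iz}$, be a normalized newform of weight $2$ on $\Gamma_0(N)$, and let $\varepsilon$ be the sign of its functional equation. We call a fundamental discriminant $d$, possibly equal to $1$, \emph{admissible} if it is prime to $N$ and is a square modulo $4N$. The twisted $L$-function $L(F,\chi_d,\cdot)$ then has sign $\varepsilon\,{\rm sgn}(d)$. Throughout the paper, $D$ denotes an admissible discriminant of sign $\varepsilon$, and $\Delta$ denotes one of sign $-\varepsilon$.

The values $L(F,\chi_D,1)$ are governed by a classical modular form. By the work of Waldspurger \cite{Wal}, see also Gross, Kohnen and Zagier \cite{GKZ}, they are essentially the squares of the coefficients of a cusp form of weight $3/2$ with the same Hecke eigenvalues as $F$. The values $L(F,\chi_\Delta,1)$ are all zero, and one would like to have a modular form which plays the same role for the derivatives.

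In 1994, Jochnowitz \cite{Joc} conjectured that such a form should be found among the $m$-adic modular forms of half-integral weight, and that it should correspond to the $m$-adic modular form $q\frac{d}{dq}F$. The motivation is that raising the weight by two reverses the sign of the functional equation. For $F$ of weight two, and in our own normalization, the problem is to find an $m$-adic cusp form $H$ of weight $5/2$, with coefficients $b(n)$, such that
\begin{equation}\label{eq-J1}
H|T_{\ell^2}=\ell\,a(\ell)H
\end{equation}
for all primes $\ell\nmid N$, and such that
\begin{equation}\label{eq-J2}
b(|\Delta|)=0\quad\Longleftrightarrow\quad L'(F,\chi_\Delta,1)=0 .
\end{equation}

Several related results are known. In the Eisenstein case, Koblitz \cite{Kob} interpolated Cohen's Eisenstein series of half-integral weight $m$-adically. Bertolini and Darmon \cite{BD} proved congruences, which they named after Jochnowitz, between Heegner points and central values of a congruent form of higher level. Bertolini, Darmon and Prasanna \cite{BDP} expressed the square of the $m$-adic logarithm of a Heegner point as a value of an $m$-adic $L$-function, when $m$ splits in the imaginary quadratic field. These two results concern one quadratic field at a time.

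There are also two constructions in which $\Delta$ varies. When $m$ divides $N$ exactly, Darmon and Tornar\'ia \cite{DT} related central derivatives to the derivatives, with respect to the weight, of the coefficients of an $m$-adic family of forms of half-integral weight. Their method depends on the multiplicative reduction at $m$. Over the complex numbers, Bruinier and Ono \cite{BO} constructed a harmonic Maass form of weight $1/2$ whose coefficient of index $|\Delta|$ is algebraic if and only if $L'(F,\chi_\Delta,1)=0$. Alfes, Griffin, Ono and Rolen \cite{AGOR} obtained such forms as theta lifts. To our knowledge, no general construction of a form satisfying \eqref{eq-J1} and \eqref{eq-J2} has been given.

We shall construct such a form for every $F$ and every prime $m\nmid N$, including $m=2$ and $m=3$. No assumption is made on $a(m)$ or on the Galois representation of $F$. The coefficients are given by
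\begin{equation}\label{eq-main}
b(|\Delta|)=\sqrt{|\Delta|}\,\log_F(y_\Delta),
\end{equation}
where $y_\Delta$ is a Heegner point on the Jacobian of $X_0(N)$, defined over $\Q(\sqrt\Delta)$, and $\log_F$ is the $m$-adic logarithm attached to $F$. The precise statement, in terms of vector-valued forms, is Theorem \ref{thm-main}. We prove existence, and we do not classify the solutions of \eqref{eq-J1}. Newforms of weight greater than two and primes dividing $N$ are not treated.

Our starting point is the work of Chen, Du, Hou and Sun \cite{CDHS} on the multipartition function $p_r(n)$. They showed that
\[
\sum_n p_r\left(\frac{m^kn+r}{24}\right)q^n
\]
is congruent modulo $m^k$ to a power of $\eta(24z)$ times a form of level one evaluated at $24z$. To do so, they extract an arithmetic progression from a weakly holomorphic form, multiply by an $\eta$-quotient congruent to $1$, and take a trace to level one, in which the extra terms vanish modulo $m^k$. The trace argument goes back to Serre \cite{Ser73}. The removal of poles by passing to a progression was applied to traces of singular moduli by Ahlgren and Ono \cite{AO}, and to general weakly holomorphic forms by Treneer \cite{Tre}.

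We apply this procedure to generating functions of traces of modular functions over CM points, and then let the modular function vary. When $m$ ramifies in the CM fields and the $m$-part of the discriminant is bounded, the CM points lie in a compact $m$-adic set. Such sets have been studied in detail by Herrero, Menares and Rivera-Letelier \cite{HMR}. On a compact set, $\log_F$ is a uniform limit of modular functions. By the ultrametric inequality the traces then converge uniformly, however many points they involve. Finally, a Heegner point on the twist by $\Delta$ can be produced from any of the fields $\Q(\sqrt{D\Delta})$, and two choices of $D$ are enough to make $m$ ramify for every $\Delta$. A related use of $m$-adic generating series, for Shimura curves with an $m$-adic uniformization, is due to Beneish, Darmon, Gehrmann and Roset \cite{BDGR}.

Since $H$ is congruent to a classical form modulo each power of $m$, the numbers \eqref{eq-main} satisfy relations in the spirit of Kronecker's class number relations. For example, for every $k$ we have
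\[
\sum_{x\in\Z}b(n-x^2)\equiv0\pmod{m^k}
\]
for all positive integers $n$ outside a set of density zero, see Theorem \ref{thm-Kronecker}.

\section{Preliminaries}\label{Sec-Prelim}

In this section we fix the notation for modular forms and Heegner divisors, and we state the known results that will be used.

Let $\C_m$ be the completion of $\Qb_m$, with absolute value normalized by $|m|_m=1/m$. We regard $\Qb$ as a subfield of both $\C$ and $\Qb_m$. For a series $g$ with coefficients in $\C_m$, let $\|g\|$ be the supremum of the $m$-adic absolute values of its coefficients. Limits of series are taken in this norm, and $g\equiv h\pmod{m^k}$ means that $\|g-h\|\le m^{-k}$.

Put $\delta=-\varepsilon$ and $e(x)=e^{2\pi ix}$. Let $\ee_s$, for $s\in\Z/2N\Z$, be the standard basis of $\C^{2N}$. The Weil representation $\rho$ of the metaplectic cover of $\SL$ is given on the usual generators by
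\[
\rho(T)\ee_s=e\left(\frac{\delta s^2}{4N}\right)\ee_s,\qquad
\rho(S)\ee_s=\frac{e(-\delta/8)}{\sqrt{2N}}\sum_{s'}e\left(-\frac{\delta ss'}{2N}\right)\ee_{s'} .
\]
For $\kappa\in\frac12+\Z$ and $\gamma\in\SL$ with lower row $(c,d)$, we lift $\gamma$ by a choice of $\sqrt{cz+d}$ and put
\[
(g|_\kappa\gamma)(z)=\sqrt{cz+d}^{\,-2\kappa}\rho(\gamma)^{-1}g(\gamma z).
\]
This does not depend on the choice.

Let $M^!_\kappa(m^t)$ be the $\Qb$-vector space of holomorphic $\C^{2N}$-valued functions on the upper half-plane which are invariant under $\Gamma_0(m^t)$, are meromorphic at the cusps, and have algebraic Fourier coefficients at $\infty$. Such a form has an expansion
\begin{equation}\label{eq-expansion}
g(z)=\sum_{s}\ \sum_{n\equiv\delta s^2\ (4N)}b(n,s)\,q^{n/4N}\ee_s .
\end{equation}
We set $b(n,s)=0$ for all other pairs $(n,s)$. We say that a series \eqref{eq-expansion} \emph{vanishes at $\infty$} if $b(n,s)=0$ for $n\le0$. The space $S_\kappa$ of cusp forms consists of the forms in $M^!_\kappa(1)$ that vanish at $\infty$.

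Let $\eta(z)$ be Dedekind's eta function. For $g\in M^!_\kappa(m^t)$, the components of $g/\eta^{2\kappa}$ are modular functions for a congruence subgroup, with poles only at the cusps. It follows that, for every $\gamma\in\SL$, the coefficients of $g|_\kappa\gamma$ lie in a number field and have bounded denominators. In particular, $\|g|_\kappa\gamma\|$ is finite.

Following Serre \cite{Ser73}, we call a series $H$ of the shape \eqref{eq-expansion}, with coefficients in $\C_m$, an \emph{$m$-adic cusp form of weight $\kappa$} if for every $k\ge1$ there are a weight $\kappa'$ and a form $g\in S_{\kappa'}$ such that
\[
\kappa'\equiv\kappa\pmod{2(m-1)m^k}\qquad\mbox{and}\qquad H\equiv g\pmod{m^k}.
\]
For a prime $\ell\nmid N$, the Hecke operator $T_{\ell^2}$ of weight $5/2$ replaces $b(n,s)$ by
\begin{equation}\label{eq-Hecke}
b(\ell^2n,\ell s)+\ell\left(\frac{\delta n}{\ell}\right)b(n,s)+\ell^3\,b(n/\ell^2,s/\ell).
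\end{equation}
Here $(n/\ell^2,s/\ell)$ is the pair $(n',s')$ with $n'\equiv\delta s'^2\pmod{4N}$, $\ell^2n'=n$ and $\ell s'=s$. The last term is omitted if there is no such pair. We also use the operator $\theta=4Nq\frac{d}{dq}$, which multiplies $b(n,s)$ by $n$.

We turn to Heegner divisors. Let $Y=Y_0(N)$, and let $J$ be the Jacobian of $X_0(N)$. For each $D$ we fix a residue $r$ modulo $2N$ with $D\equiv r^2\pmod{4N}$. Let $n>0$ and $n\equiv\delta s^2\pmod{4N}$. We denote by $\mathcal Q^\pm$ the set of positive definite integral binary quadratic forms $Q=[NA,B,C]$ with
\[
B^2-4NAC=-|D|n,\qquad B\equiv\pm rs\pmod{2N}.
\]
The genus character of \cite[Section I.2]{GKZ} is defined as follows. If $\gcd(A,B,C,D)>1$, then $\chi_D(Q)=0$. Otherwise $\chi_D(Q)=\left(\frac Du\right)$, where $u$ is any integer prime to $D$ which is represented by a form $[N_1A,B,N_2C]$ with $N_1N_2=N$ and $N_1,N_2>0$. Let $\alpha_Q\in Y$ be the CM point defined by $Q$, and let $w_Q\in\{1,2,3\}$ be the order of its stabilizer in $\Gamma_0(N)/\{\pm1\}$. Put
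\[
Z_D^\pm(n,s)=\sum_{Q\in\mathcal Q^\pm/\Gamma_0(N)}\frac{\chi_D(Q)}{w_Q}(\alpha_Q),\qquad
Z_D(n,s)=Z_D^+(n,s)+\delta Z_D^-(n,s).
\]
A function on $Y$ is evaluated on divisors by linearity. Let $P_D(n,s)\in J(\Qb)\otimes\Q$ be the class of $Z_D(n,s)-\deg Z_D(n,s)\cdot(\infty)$.

We need two standard properties of these divisors, see \cite{GKZ} and \cite[Sections 5 and 7]{BO}. They are defined over $\Q(\sqrt D,\sqrt{\delta n})$, and for every prime $\ell\nmid N$ the Hecke correspondence $T_\ell$ acts by
\begin{equation}\label{eq-HeckeZ}
T_\ell Z_D(n,s)=Z_D(\ell^2n,\ell s)+\left(\frac{\delta n}{\ell}\right)Z_D(n,s)+\ell\,Z_D(n/\ell^2,s/\ell).
\end{equation}

The following theorem is due to Zagier \cite{Zag} for $N=1$. For general $N$, it is the weight zero case of the twisted Millson theta lift, see \cite{AGOR} and Alfes-Neumann and Schwagenscheidt \cite{AS}.

\begin{thm}\label{thm-lift}
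Let $\varphi$ be a regular function on $Y$, defined over $\Qb$, whose Fourier expansion at each cusp has constant term zero. Then there is a form $g\in M^!_{1/2}(1)$ whose coefficients satisfy
\[
b(n,s)=\frac1{\sqrt n}\,\varphi(Z_D(n,s))
\]
for $n>0$, and vanish for $n<0$ unless $|nD|$ is a square.
\end{thm}

The lift is constructed in these references as a form with complex coefficients. Its coefficients of positive index are algebraic, and the space of weakly holomorphic forms has a basis with rational coefficients \cite{McG}. So applying a $\Qb$-linear projection $\C\to\Qb$ to the coefficients gives the statement above.

When $n=|\Delta|$ and $\Delta\equiv s^2\pmod{4N}$, the roles of $D$ and $\Delta$ in the genus character can be interchanged.

\begin{lem}\label{lem-sym}
For a positive definite form $Q=[NA,B,C]$ of discriminant $D\Delta$, we have $\chi_D(Q)=\chi_\Delta(Q)$.
\end{lem}

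\pf Suppose that a prime $\ell$ divides $A$, $B$ and $C$. Then $D\Delta/\ell^2$ is a discriminant. Since $D$ and $\Delta$ are fundamental, $\ell$ divides both of them, and both characters vanish. If $\gcd(A,B,C)=1$, then one of the forms $[N_1A,B,N_2C]$ is primitive. It properly represents a positive integer $u$ prime to $2D\Delta$. As $D\Delta$ is a square modulo $u$, we get $\left(\frac Du\right)=\left(\frac\Delta u\right)$. \qed

Thus $Z_D(|\Delta|,s)$ is the divisor twisted by $\chi_\Delta$ that is studied in \cite{BO}. For $P\in J(\Qb)\otimes\Q$, let $P^F$ be its projection to the subspace of $J(\Qb)\otimes\Qb$ on which $T_\ell$ acts as $a(\ell)$ for all $\ell\nmid N$. We shall use the following known results.

\begin{thm}\label{thm-known}
\begin{enumerate}
\item[\rm (1)] Every Galois conjugate of $P_D(|\Delta|,s)$ is equal to $\pm P_D(|\Delta|,s)$.
\item[\rm (2)] There are numbers $c(D)\in\C$ and vectors $v(\Delta,s)\in J(\Qb)\otimes\C$ such that
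\[
P_D(|\Delta|,s)^F=c(D)\,v(\Delta,s)
\]
for all $D$, $\Delta$ and $s$ with $\Delta\equiv s^2\pmod{4N}$.
\item[\rm (3)] If $\gcd(D,\Delta)=1$, then $P_D(|\Delta|,s)^F\ne0$ if and only if
\[
L(F,\chi_D,1)\,L'(F,\chi_\Delta,1)\ne0 .
\]
\item[\rm (4)] Prescribe a class in $\Q_\ell^\times/\Q_\ell^{\times2}$ for each of finitely many primes $\ell\nmid N$. Then there exist $D$ and $\Delta$ in these classes with $L(F,\chi_D,1)\ne0$ and $L'(F,\chi_\Delta,1)\ne0$.
\end{enumerate}
\end{thm}

Part (1) is \cite[Lemma 5.1]{BO}. Part (2) is the twisted Gross--Kohnen--Zagier theorem of Bruinier and Ono \cite[Theorem 7.7]{BO}, in which the $c(D)$ are coefficients of the form of weight $3/2$ attached to $F$. Part (3) is the Gross--Zagier formula for a genus character \cite{GZ}, see \cite[Theorem 1.1]{CST} for arbitrary discriminants. Here one uses that the Fricke involution interchanges $Z_D^+$ and $Z_D^-$ and acts on $F$ by $\delta$, so that the two terms of $Z_D$ contribute equally. Part (4) is due to Friedberg and Hoffstein \cite[Theorem B]{FH}.

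Lastly, let $\omega_F$ be the invariant differential on $J$ corresponding to $F\,dq/q$. Composing the $m$-adic logarithm of $J$ with $\omega_F$ gives a homomorphism
\[
\log_F\colon J(\Qb_m)\longrightarrow\C_m .
\]
It is continuous on $J(L)$ for each finite extension $L$ of $\Q_m$, and it satisfies $\log_F\circ\,T_\ell=a(\ell)\log_F$ for $\ell\nmid N$. Extending it $\Qb$-linearly, we have $\log_F(P)=\log_F(P^F)$. When the coefficients of $F$ are not all rational, we also need the $m$-adic analytic subgroup theorem, see Fuchs and Pham \cite{FP}.

\begin{thm}\label{thm-subgroup}
Let $\mathcal A$ be an abelian variety over $\Qb$, and let $V$ be a nonzero $\Qb$-subspace of its Lie algebra. Suppose that the $m$-adic logarithm of a point $P\in\mathcal A(\Qb)$ is nonzero and lies in $V\otimes\C_m$. Then $P$ lies in an algebraic subgroup of $\mathcal A$ whose Lie algebra is contained in $V$.
\end{thm}

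\section{Generating functions of traces modulo $m^k$}\label{Sec-gfun}

In this section we prove that the traces of a continuous function over suitable CM points generate an $m$-adic cusp form. We call a function $\lambda\colon Y(\Qb_m)\to\C_m$ \emph{continuous} if its restriction to $Y(L)$ is continuous for each finite extension $L$ of $\Q_m$. For an integer $\nu\ge0$, put
\begin{equation}\label{eq-G}
G_{\lambda,D,\nu}(z)=\sum_s\ \sum_{\substack{n>0,\ n\equiv\delta s^2\ (4N)\\ \ord_m n=\nu}}\frac{\lambda(Z_D(n,s))}{\sqrt n}\,q^{n/4N}\ee_s .
\end{equation}

Let $\mathcal V_\kappa$ be the closure, in the space of bounded series with coefficients in $\C_m$, of the set of forms in $\bigcup_tM^!_\kappa(m^t)$ that vanish at $\infty$. These forms may have poles at the other cusps. Since $\Qb$ is dense in $\C_m$, the set $\mathcal V_\kappa$ is a closed $\C_m$-subspace.

\begin{thm}\label{thm-gfun}
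Let $\lambda_0$ be a continuous function, let $\ell\equiv1\pmod N$ be a prime, and put
\[
\lambda(x)=\lambda_0(T_\ell x)-(\ell+1)\lambda_0(x).
\]
If $\nu+\ord_mD$ is odd, then $G_{\lambda,D,\nu}$ belongs to $\mathcal V_{1/2}$ and is an $m$-adic cusp form of weight $1/2$.
\end{thm}

The proof has three steps. We begin with the level reduction, which adapts the trace argument of \cite{CDHS} and \cite{Ser73}. The same $\eta$-quotient removes both the power of $m$ from the level and the poles at the other cusps.

\begin{lem}\label{lem-level}
Every element of $\mathcal V_\kappa$ is an $m$-adic cusp form of weight $\kappa$.
\end{lem}

\pf It is clear from the definition that a limit of $m$-adic cusp forms of weight $\kappa$ is again such a form. So it is enough to treat a form $g\in M^!_\kappa(m^t)$ that vanishes at $\infty$, where $t\ge1$. Let
\begin{equation}\label{eq-E}
\mathcal E_t(z)=\left(\frac{\eta(z)^{m^t}}{\eta(m^tz)}\right)^{24}.
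\end{equation}
This is a modular form of weight $w=12(m^t-1)$ on $\Gamma_0(m^t)$ without zeros in the upper half-plane. Its expansion lies in $1+mq\Z[[q]]$, and hence
\begin{equation}\label{eq-Eone}
\mathcal E_t^{m^j}\equiv1\pmod{m^{j+1}}.
\end{equation}

Let $\gamma\in\SL$ have lower left entry $c$, where $m^t\nmid c$. We can write
\[
\begin{pmatrix}m^t&0\\0&1\end{pmatrix}\gamma=\gamma'\begin{pmatrix}A&B\\0&C\end{pmatrix},
\]
with $\gamma'\in\SL$, $A=\gcd(c,m^t)$, $B\in\Z$ and $C=m^t/A$. Since $\eta^{24}$ has weight $12$ and level one, we obtain
\begin{equation}\label{eq-Egamma}
\mathcal E_t|_w\gamma=C^{12}\,\frac{\eta(z)^{24m^t}}{\eta\left(\frac{Az+B}{C}\right)^{24}} .
\end{equation}
The expansion of \eqref{eq-Egamma} begins with the positive exponent $m^t-A/C$. Its coefficients lie in $C^{12}\Z[e(1/C)]$, and $m$ divides $C$.

Put $\kappa_j=\kappa+wm^j$, and let $\gamma_0=1,\gamma_1,\ldots,\gamma_h$ represent the cosets in $\Gamma_0(m^t)\backslash\SL$. The trace
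\[
g_j=\sum_{i=0}^h\big(g\,\mathcal E_t^{m^j}\big)\big|_{\kappa_j}\gamma_i
=g\,\mathcal E_t^{m^j}+\sum_{i=1}^h(g|_\kappa\gamma_i)\,(\mathcal E_t|_w\gamma_i)^{m^j}
\]
belongs to $M^!_{\kappa_j}(1)$. For large $j$, every term on the right has only positive exponents, so that $g_j\in S_{\kappa_j}$. By \eqref{eq-Eone} and \eqref{eq-Egamma},
\[
\|g_j-g\|\le\max\Big(m^{-j-1}\|g\|,\ m^{-12m^j}\max_i\|g|_\kappa\gamma_i\|\Big),
\]
which tends to zero. Since $2(m-1)m^j$ divides $\kappa_j-\kappa$, the lemma follows. \qed

Next we extract the terms whose index has a given valuation. For a series $g$ as in \eqref{eq-expansion}, let $g^{(\nu)}$ be the sum of its terms with $n\ne0$ and $\ord_mn=\nu$.

\begin{lem}\label{lem-sieve}
\begin{enumerate}
\item[\rm (1)] The operator $\theta$ maps $\mathcal V_\kappa$ into $\mathcal V_{\kappa+2}$.
\item[\rm (2)] If $g\in M^!_\kappa(1)$ and $g^{(\nu)}$ vanishes at $\infty$, then $g^{(\nu)}\in\mathcal V_\kappa$.
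\end{enumerate}
\end{lem}

\pf Fix an integer $n_0$. Let $W_\kappa$ be the space of forms in $\bigcup_tM^!_\kappa(m^t)$ whose coefficients at $\infty$ vanish for $n<n_0$, and let $\mathcal W_\kappa$ be its closure.

Let $E_2$ be the normalized quasimodular Eisenstein series of weight $2$. For $f\in W_\kappa$, the Serre derivative $\theta f-\frac{\kappa N}{3}E_2f$ belongs to $W_{\kappa+2}$. Moreover, $E_2(z)$ is the limit of the forms $E_2(z)-m^tE_2(m^tz)$, which are modular of weight $2$ on $\Gamma_0(m^t)$. Hence $\theta f\in\mathcal W_{\kappa+2}$. As $\theta$ does not increase the norm, it maps $\mathcal W_\kappa$ into $\mathcal W_{\kappa+2}$. The case $n_0=1$ is part (1).

For part (2), choose $n_0\le0$ such that $g\in W_\kappa$. We first show by induction on $\mu$ that $g^{(\mu)}\in\mathcal W_\kappa$ for all $\mu\ge0$. By the induction hypothesis,
\[
f=g-g^{(0)}-\cdots-g^{(\mu-1)}
\]
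belongs to $\mathcal W_\kappa$, and all of its indices are divisible by $m^\mu$. Multiplication by $\mathcal E_1^{-1}$ lowers the weight by $12(m-1)$, and it preserves the norm and the order at $\infty$. Therefore, with $e_j=6(m-1)m^j$, we have
\begin{equation}\label{eq-limit}
\mathcal E_1^{-m^j}\,(m^{-\mu}\theta)^{e_j}f\in\mathcal W_\kappa .
\end{equation}
For $n$ divisible by $m^\mu$, the integer $(n/m^\mu)^{e_j}$ is congruent modulo $m^{j+1}$ to $1$ if $\ord_mn=\mu$, and to $0$ otherwise. Together with \eqref{eq-Eone}, this shows that the series \eqref{eq-limit} tends to $g^{(\mu)}$ as $j\to\infty$. This finishes the induction.

Now choose $f_j\in W_\kappa$ tending to $g^{(\nu)}$. Let $\pi$ be the map which keeps the terms with $n\le0$. The space $\pi(W_\kappa)$ has finite dimension. Choose $u_1,\ldots,u_h\in W_\kappa$ whose images form a basis of it in reduced echelon form. Then
\[
\pi(f_j)=\sum_{i=1}^hc_{ij}\,\pi(u_i),
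\]
where each $c_{ij}$ is a coefficient of $f_j$ with $n\le0$. Since $g^{(\nu)}$ vanishes at $\infty$, the $c_{ij}$ tend to zero as $j\to\infty$. So the forms $f_j-\sum_ic_{ij}u_i$ vanish at $\infty$ and tend to $g^{(\nu)}$. \qed

The remaining step is to confine the CM points occurring in \eqref{eq-G} to a compact set. For a finite extension $L$ of $\Q_m$, let $\mathcal Y_L$ be the set of points of $Y(L)$ with integral $j$-invariant. It is closed in $X_0(N)(L)$, and hence compact.

\begin{lem}\label{lem-compact}
Suppose that $\nu+\ord_mD$ is odd. Then there is a finite extension $L$ of $\Q_m$ such that $\mathcal Y_L$ contains the support of $Z_D(n,s)$ whenever $\ord_mn=\nu$.
\end{lem}

\pf Put $d=-|D|n$, and let $\mathcal O$ be the order of discriminant $d$ in $K=\Q(\sqrt d)$. Let $Q=[NA,B,C]$ have discriminant $d$. The point $\alpha_Q$ represents an isogeny between the elliptic curves attached to the forms $[NA,B,C]$ and $[A,B,NC]$. Both curves admit multiplication by $\mathcal O$. So $\alpha_Q$ has integral $j$-invariant and is defined over the ring class field $K_{\mathcal O}$ of $\mathcal O$.

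Since $\ord_md$ is odd, $K_m=K\otimes\Q_m$ is a ramified quadratic extension of $\Q_m$. By class field theory, the decomposition group of $K_{\mathcal O}/K$ at the prime above $m$ is a quotient of
\[
K_m^\times\big/\Q_m^\times(\mathcal O\otimes\Z_m)^\times .
\]
This group has order $2m^i$, where $m^i$ is the exact power of $m$ dividing the conductor of $\mathcal O$. As $2i\le\nu+\ord_mD$, the point $\alpha_Q$ is defined over an extension of $\Q_m$ whose degree is bounded independently of $n$ and $Q$. There are only finitely many extensions of $\Q_m$ of bounded degree, and we take $L$ to be their compositum. \qed

We can now combine the three lemmas.

\medskip
\noindent{\it Proof of Theorem \ref{thm-gfun}.}
Let $L$ be as in Lemma \ref{lem-compact}. The correspondence $T_\ell$ is defined over $\Q$, has degree $\ell+1$, and preserves the integrality of the $j$-invariant. Hence there is a finite extension $L'$ of $L$ such that $T_\ell x$ is supported on $\mathcal Y_{L'}$ for all $x\in\mathcal Y_L$.

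By Kaplansky's non-archimedean Stone--Weierstrass theorem \cite{Kap}, an algebra of continuous $\C_m$-valued functions on a compact space is uniformly dense if it contains the constants and separates points. The curve $Y$ is affine, so its regular functions separate the points of $\mathcal Y_{L'}$. Since $\Qb$ is dense in $\C_m$, there are regular functions $\psi_j$ on $Y$, defined over $\Qb$, which tend to $\lambda_0$ uniformly on $\mathcal Y_{L'}$. The regular functions
\[
\varphi_j(x)=\psi_j(T_\ell x)-(\ell+1)\psi_j(x)
\]
then tend to $\lambda$ uniformly on $\mathcal Y_L$.

Because $\ell\equiv1\pmod N$, the correspondence $T_\ell$ multiplies the constant term of a modular function at each cusp by $\ell+1$. So all constant terms of $\varphi_j$ vanish. Let $g_j\in M^!_{1/2}(1)$ be the form attached to $\varphi_j$ by Theorem \ref{thm-lift}. Every negative index $n$ occurring in $g_j$ satisfies
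\[
\ord_mn\equiv\ord_mD\not\equiv\nu\pmod2 .
\]
Thus $g_j^{(\nu)}$ vanishes at $\infty$, and Lemma \ref{lem-sieve} gives $g_j^{(\nu)}\in\mathcal V_{1/2}$.

The multiplicities in $Z_D(n,s)$ lie in $\frac16\Z$. By Lemma \ref{lem-compact} and the ultrametric inequality,
\[
\big\|g_j^{(\nu)}-G_{\lambda,D,\nu}\big\|\le|6|_m^{-1}\,m^{\nu/2}\sup_{x\in\mathcal Y_L}|\varphi_j(x)-\lambda(x)|_m .
\]
The right hand side tends to zero. Therefore $G_{\lambda,D,\nu}\in\mathcal V_{1/2}$, and this series is an $m$-adic cusp form by Lemma \ref{lem-level}. \qed

\section{Central derivatives and congruences modulo $m^k$}\label{Sec-main}

We now apply Theorem \ref{thm-gfun} to the logarithm $\log_F$. This yields the form required in \eqref{eq-J1} and \eqref{eq-J2}, and then the congruences between Heegner points.

\begin{thm}\label{thm-main}
Let $F$ be a newform of weight $2$ on $\Gamma_0(N)$, and let $m$ be a prime not dividing $N$. Let $D_0$ be an admissible discriminant with $L(F,\chi_{D_0},1)\ne0$. Then there is an $m$-adic cusp form
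\[
H(z)=\sum_{n,s}b(n,s)\,q^{n/4N}\ee_s
\]
of weight $5/2$ with the following properties.
\begin{enumerate}
\item[\rm (1)] For every prime $\ell\nmid N$, including $\ell=m$, we have $H|T_{\ell^2}=\ell\,a(\ell)H$.
\item[\rm (2)] For every admissible discriminant $\Delta$ of sign $-\varepsilon$ and every $s$ with $\Delta\equiv s^2\pmod{4N}$, we have
\[
b(|\Delta|,s)=\sqrt{|\Delta|}\,\log_F\big(P_{D_0}(|\Delta|,s)\big).
\]
\item[\rm (3)] For all such $\Delta$ and $s$, the coefficient $b(|\Delta|,s)$ vanishes if and only if $L'(F,\chi_\Delta,1)=0$.
\end{enumerate}
\end{thm}

By Theorem \ref{thm-known}(4), such a $D_0$ always exists, and $H$ is nonzero. Before giving the proof, we compare the Heegner points coming from different choices of $D$.

\begin{lem}\label{lem-compare}
Let $D_0$ and $D_1$ be admissible discriminants with $L(F,\chi_{D_i},1)\ne0$ for $i=0,1$. Then there is a nonzero constant $\beta\in\Qb$ such that
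\begin{equation}\label{eq-beta}
\log_F\big(P_{D_0}(|\Delta|,s)\big)=\beta\log_F\big(P_{D_1}(|\Delta|,s)\big)
\end{equation}
for all $\Delta$ and $s$ with $\Delta\equiv s^2\pmod{4N}$. Moreover, the number \eqref{eq-beta} vanishes if and only if $L'(F,\chi_\Delta,1)=0$.
\end{lem}

\pf We refer to the four parts of Theorem \ref{thm-known}. Suppose that $L(F,\chi_D,1)\ne0$. By (4), there is a $\Delta$ prime to $D$ with $L'(F,\chi_\Delta,1)\ne0$. Then (2) and (3) show that $c(D)\ne0$.

Now let $\Delta$ be arbitrary. By (4), there is a $D$ prime to $\Delta$ with $L(F,\chi_D,1)\ne0$. Since $c(D)\ne0$, parts (2) and (3) give
\begin{equation}\label{eq-v}
v(\Delta,s)\ne0\quad\Longleftrightarrow\quad L'(F,\chi_\Delta,1)\ne0 .
\end{equation}
Put $\beta=c(D_0)/c(D_1)$. Then $P_{D_0}(|\Delta|,s)^F=\beta P_{D_1}(|\Delta|,s)^F$ for all $\Delta$ and $s$. Both projections lie in $J(\Qb)\otimes\Qb$ and are nonzero for some $\Delta$, so $\beta$ is algebraic. Applying $\log_F$ gives \eqref{eq-beta}.

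Write $P=P_{D_0}(|\Delta|,s)$. In view of \eqref{eq-v}, it remains to prove that $P^F\ne0$ implies $\log_F(P)\ne0$. Let $\mathcal A$ be the quotient of $J$ attached to $F$. It is simple over $\Q$, and $\omega_F$ is the pullback of a differential on $\mathcal A$. If $P^F\ne0$, then a suitable multiple of $P$ gives a point $R\in\mathcal A(\Qb)$ of infinite order. By (1), we may assume that every Galois conjugate of $R$ is $\pm R$. The identity component of the Zariski closure of $\Z R$ is then a nonzero abelian subvariety defined over $\Q$. Hence $\Z R$ is Zariski dense in $\mathcal A$.

The logarithm of $R$ in the Lie algebra of $\mathcal A$ is nonzero, because $R$ has infinite order. If $\dim\mathcal A=1$, this already shows that $\log_F(P)\ne0$. If $\dim\mathcal A>1$ and $\log_F(P)=0$, we apply Theorem \ref{thm-subgroup} with $V$ the kernel of $\omega_F$. It places $R$ in a proper algebraic subgroup of $\mathcal A$, which is a contradiction. \qed

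\noindent{\it Proof of Theorem \ref{thm-main}.}
Consider the continuous function
\[
\lambda(x)=\log_F\big((x)-(\infty)\big).
\]
We have $\lambda(Z_D(n,s))=\log_F(P_D(n,s))$. Since $T_\ell(\infty)=(\ell+1)(\infty)$, we also have
\begin{equation}\label{eq-eigen}
\lambda(T_\ell x)=a(\ell)\lambda(x)
\end{equation}
for all primes $\ell\nmid N$. Take a prime $\ell\equiv1\pmod N$. The bound $|a(\ell)|\le2\sqrt\ell$ shows that $a(\ell)\ne\ell+1$. So $\lambda$ has the shape required in Theorem \ref{thm-gfun}, with $\lambda_0=\lambda/(a(\ell)-\ell-1)$.

Since $m\nmid N$, Theorem \ref{thm-known}(4) provides an admissible discriminant $D_1$ such that
\[
L(F,\chi_{D_1},1)\ne0\qquad\mbox{and}\qquad\ord_mD_1\not\equiv\ord_mD_0\pmod2 .
\]
For $i=0,1$, put
\begin{equation}\label{eq-Hi}
H_i=\sum_{\substack{\nu\ge0\\ \nu+\ord_mD_i\ {\rm odd}}}\theta\,G_{\lambda,D_i,\nu}.
\end{equation}
For $n>0$ with $n\equiv\delta s^2\pmod{4N}$, the coefficients of $H_i$ are
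\begin{equation}\label{eq-bi}
b_i(n,s)=\begin{cases}\sqrt n\,\lambda(Z_{D_i}(n,s)),&\mbox{if $\ord_m(nD_i)$ is odd,}\\[4pt]
0,&\mbox{otherwise.}\end{cases}
\end{equation}

Each term of \eqref{eq-Hi} belongs to $\mathcal V_{5/2}$, by Theorem \ref{thm-gfun} and Lemma \ref{lem-sieve}(1). To see that the sum converges, let $L_2$ be the compositum of the quadratic extensions of $\Q_m$. The divisor $6Z_{D_i}(n,s)$ has integral multiplicities and is defined over $\Q(\sqrt{D_i},\sqrt{\delta n})$, which is contained in $L_2$. Moreover, $\log_F$ is bounded on the compact group $J(L_2)$. Hence there is a constant $C$, independent of $\nu$, such that
\[
\|\theta\,G_{\lambda,D_i,\nu}\|\le Cm^{-\nu/2}.
\]
It follows that $H_i\in\mathcal V_{5/2}$. With $\beta$ as in Lemma \ref{lem-compare}, we define
\[
H=H_0+\beta H_1 .
\]
By Lemma \ref{lem-level}, this is an $m$-adic cusp form of weight $5/2$.

Let $\ell\nmid N$ be any prime. The indices $\ell^2n$, $n$ and $n/\ell^2$ have $m$-adic valuations of the same parity, also when $\ell=m$. So if $\ord_m(nD_i)$ is even, the coefficient of index $(n,s)$ vanishes in both $H_i$ and $H_i|T_{\ell^2}$. If $\ord_m(nD_i)$ is odd, then by \eqref{eq-Hecke} and \eqref{eq-bi} this coefficient of $H_i|T_{\ell^2}$ equals
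\[
\ell\sqrt n\;\lambda\Big(Z_{D_i}(\ell^2n,\ell s)+\Big(\frac{\delta n}{\ell}\Big)Z_{D_i}(n,s)+\ell\,Z_{D_i}(n/\ell^2,s/\ell)\Big).
\]
By \eqref{eq-HeckeZ} and \eqref{eq-eigen}, this is $\ell\,a(\ell)\,b_i(n,s)$, which proves (1).

For a given $\Delta$, exactly one of $\ord_m(\Delta D_0)$ and $\ord_m(\Delta D_1)$ is odd. In the first case, (2) is immediate from \eqref{eq-bi}. In the second case, it follows from \eqref{eq-bi} and \eqref{eq-beta}. Finally, (3) follows from (2) and Lemma \ref{lem-compare}. \qed

The Hecke operators only relate coefficients within one square class. The modularity of $H$ also relates different square classes, and thus Heegner points defined over different quadratic fields. To see this, we multiply by a theta series, as Ono and Skinner \cite{OS} did for classical forms.

\begin{thm}\label{thm-Kronecker}
Let $b(n,s)$ be as in Theorem \ref{thm-main}, let $s\in\Z/2N\Z$, and let $k$ be a positive integer. Then
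\begin{equation}\label{eq-Kronecker}
\sum_{x\in\Z}b(n-x^2,s)\equiv0\pmod{m^k}
\end{equation}
for all positive integers $n$ outside a set of density zero. Moreover, there is a set of primes $\ell$ of positive density such that \eqref{eq-Kronecker} holds whenever $\ell$ divides $n$ exactly once.
\end{thm}

\pf Choose $g\in S_\kappa$ with $H\equiv g\pmod{m^k}$, and let $g_s$ be its component at $\ee_s$. The sum in \eqref{eq-Kronecker} is congruent modulo $m^k$ to the coefficient of $q^n$ in
\[
f(z)=g_s(4Nz)\sum_{x\in\Z}q^{x^2}.
\]
This is a cusp form of integral weight $\kappa+\frac12$ on $\Gamma_1(M)$ for some $M$. Choose a positive integer $u$ such that the coefficients of $uf$ are integers of a number field. By a theorem of Serre \cite[Th\'eor\`eme 4.7 and \S6.4]{Ser76}, almost all of these coefficients are divisible by $um^k$. By the same reference, $(uf)|T_\ell\equiv0\pmod{um^k}$ for a set of primes $\ell\nmid M$ of positive density. For $n'$ prime to $\ell$, the coefficient of $q^{n'}$ in $f|T_\ell$ is the coefficient of $q^{\ell n'}$ in $f$. Both assertions follow. \qed

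\section{Examples}

We close by specializing Theorem \ref{thm-main} and Theorem \ref{thm-Kronecker} to two elliptic curves, one of each sign.

\begin{exam}
Let $E$ be the curve $y^2+y=x^3-x$ of conductor $37$, and let $m\ne37$ be a prime. There is an $m$-adic cusp form of weight $5/2$ with the following properties. For a positive admissible discriminant $\Delta\equiv s^2\pmod{148}$, the coefficient $b(\Delta,s)$ vanishes if and only if the twist of $E$ by $\Delta$ has analytic rank at least three. Moreover,
\[
b(1,1)=\log_E(P),\qquad b(4,2)=-6\log_E(P),\qquad b(9,3)=-12\log_E(P),
\]
where $P=(0,0)$ and $\log_E$ is the $m$-adic logarithm of $E$.
\end{exam}

\pf Here $\varepsilon=-1$, so the twists in question have odd analytic rank, and the first assertion is Theorem \ref{thm-main}(3). Since $L'(E,1)\ne0$, we have $b(1,1)\ne0$. The point $P$ has infinite order, so we may rescale $H$ to make $b(1,1)=\log_E(P)$. Theorem \ref{thm-main}(1) gives
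\[
b(\ell^2,\ell)=\ell\,(a(\ell)-1)\,b(1,1),
\]
and we have $a(2)=-2$ and $a(3)=-3$. \qed

For square-free $n\equiv7\pmod8$, the coefficients of weight $3/2$ in Tunnell's theorem on congruent numbers \cite{Tun} all vanish. Theorem \ref{thm-main} supplies coefficients which carry information about these $n$.

\begin{exam}
Let $m$ be an odd prime. There is an $m$-adic cusp form of weight $5/2$ with the following property. For square-free $n\equiv7\pmod8$ and $s^2\equiv-n\pmod{128}$, the coefficient $b(n,s)$ is nonzero if and only if the curve
\[
y^2=x^3-n^2x
\]
has analytic rank one. In that case $n$ is a congruent number. The coefficients of this form satisfy the congruences of Theorem \ref{thm-Kronecker}.
\end{exam}

\pf Let $F$ be the newform of the curve $y^2=x^3-x$. Then $N=32$, $\varepsilon=1$ and $L(F,1)\ne0$, so we may take $D_0=1$. The negative admissible discriminants are the integers $-n$ with $n\equiv7\pmod8$ square-free, and the twist by $-n$ is the curve displayed above. The equivalence is Theorem \ref{thm-main}(3). If $b(n,s)\ne0$, then the Heegner point in Theorem \ref{thm-main}(2) gives a rational point of infinite order on this twist, so $n$ is a congruent number. \qed

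\end{document}
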